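\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\renewcommand{\thelemma}{\Roman{section}.\arabic{lemma}}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\gothg}{\mathfrak g}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title{Siegel modular varieties of large level\\ in positive characteristic}
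\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A congruence subgroup $\Gamma\subseteq\Sp(2g,\ZZ)$ determines a moduli space $X_\Gamma$ of abelian varieties with level structure, and one expects only a few of these spaces to be unirational. Over $\CC$ this is approached through the Kodaira dimension. For instance, Sankaran~\cite{San} proved that the moduli space of $(1,t)$-polarised abelian surfaces with bilevel structure is of general type for odd $t\ge17$. Borisov~\cite{Bor} proved that for $g=2$ all but finitely many $X_\Gamma$ are of general type.

If the level is prime to $p$ then $X_\Gamma$ also exists in characteristic~$p$. There the Kodaira dimension does not decide the question, because a variety of general type can be unirational~\cite{Shi}. We prove the finiteness statement nevertheless, for every $g$ and every $p$ (Corollary~\ref{siegel}).
\medskip

{\bf Theorem.} {\sl Let $k$ be an algebraically closed field of characteristic $p>0$, and let $g\ge2$ and $b\ge0$. For all but finitely many congruence subgroups $\Gamma\subseteq\Sp(2g,\ZZ)$ of level prime to $p$, the variety $X_\Gamma$ over $k$ is not covered by curves of genus at most~$b$. In particular only finitely many $X_\Gamma$ are uniruled, separably or not.}
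\medskip

Thus the bilevel threefolds are not unirational in characteristic $p$ when $t$ is large and prime to~$p$. The Theorem is a special case of a uniform adelic open image theorem, Theorem~\ref{mainthm}. That result applies to any principally polarised family with open symplectic monodromy, over a base of any dimension and with any Newton polygon. It bounds the index of the monodromy along all curves of genus at most $b$ through the generic point, except those on which the family is constant up to isogeny. It therefore applies to moduli of curves and to Newton strata as well.

As far as we know, no such finiteness theorem was available in characteristic $p$ for a base of dimension greater than one. For a one-dimensional base, the growth of the genus is the subject of work of Cadoret and Tamagawa~\cite{CT}. Sawin~\cite{Saw} showed that $\overline{\cM}_{1,n}$ is usually not uniruled by using ordinary cusp forms; we do not need their existence. The recent hyperbolicity and finiteness results of \cite{BPZ,Che} concern smooth families over a complete or a fixed base. A rational curve on $X_\Gamma$, by contrast, may meet the boundary and the quotient singularities arbitrarily often, with arbitrary wild ramification.

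We compare the height of a curve with its ramification, as is done in characteristic zero in \cite{BT,LY}. An Arakelov inequality bounds the height by the ramification, but only after an isogeny of $p$-power degree, which may move the curve out of the given family. Tai's method~\cite{Tai} of counting modular forms and obstructions, used also in \cite{Bor,San}, bounds the ramification by a small multiple of the height. To combine the two we choose the isogeny so that it has no continuous moduli, and we make the count uniform over subvarieties of a fixed compactification.

The bounds obtained depend on $p$ and are not made explicit. We say nothing about curves that miss the generic point, so we do not prove the full function field analogue of Serre's uniformity conjecture.

\section{Background}

Fix $g\ge2$, a prime $p$, and compatible primitive roots of unity in $\overline{\FF}_p$. All levels are prime to $p$, and $\ell$ is always a prime different from~$p$. The letters $C_1,C_2,\dots$ denote positive constants depending only on $g$ and~$p$. We put
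\[
G_\ell=\Sp(2g,\ZZ_\ell),\qquad G=\prod_{\ell\ne p}G_\ell,
\]
and write $G(m)$ for the kernel of reduction mod~$m$. If $A$ is a principally polarised abelian variety of dimension $g$ over a field containing $\overline{\FF}_p$, its {\em monodromy} $\Pi(A)\subseteq G$ is the image of the Galois representation $\rho$ on $TA=\prod_\ell T_\ell A$.

If $\Gamma\subseteq\Sp(2g,\ZZ)$ contains the principal congruence subgroup of level $m\ge3$, then $X_\Gamma$ is the quotient by $\Gamma$ of the moduli space $\cA_g(m)$ with symplectic level~$m$ structure. We say that a variety $V$ over $k$ is {\em covered by curves of genus at most $b$} if there are an algebraically closed field $k'\supseteq k$, the function field $K$ of a smooth projective curve of genus at most $b$ over $k'$, and a dominant $k$-morphism $\Spec K\to V$ that does not factor through $\Spec k'$. A uniruled variety has this property with $b=0$.

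Until the end of Theorem~\ref{mainthm} we work in the following situation. We are given algebraically closed fields $k\subseteq k'$ of characteristic $p$, the function field $K$ of a smooth projective curve of genus $b$ over $k'$, and a principally polarised abelian variety $A$ of dimension $g$ over~$K$. We assume:
\begin{itemize}
\item[(a)] $A_{\bar K}$ is not isogenous to an abelian variety defined over $k'$;
\item[(b)] $A_{\bar K}\cong A_0\otimes_{K_0}\bar K$, where $K_0\subset\bar K$ is a finitely generated extension of $k$ and $A_0$ is principally polarised over $K_0$, with $[G:\Pi(A_0)]\le i$.
\end{itemize}
We identify $TA$ with $TA_0$. Note that (b) implies $\End(A_{\bar K})=\ZZ$.

We use toroidal compactifications in dimension $8g$. Choose a smooth projective admissible cone decomposition and take its barycentric subdivision, so that no two rays of one cone are equivalent under $\GL(8g,\ZZ)$. For $m\ge3$ let $Y_m$ be the resulting compactification of $\cA_{8g}(m)$, and put $\cG_m=\Sp(16g,\ZZ/m)/{\pm1}$. We need the following facts from \cite[IV.6, V.2, V.5]{FC}.
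\begin{itemize}
\item[(Y1)] $Y_m$ is smooth and projective, with simple normal crossings boundary. The group $\cG_m$ acts on it. By our choice of decomposition, an element fixing a point preserves each boundary component through that point.
\item[(Y2)] If $m\mid N$ then $Y_N\to Y_m$ is the quotient by $\ker(\cG_N\to\cG_m)$. At a point on exactly $r$ boundary components it is given \'etale locally by $t_j=u_j^{N/m}$, $1\le j\le r$, where $t_j$ and $u_j$ are equations of those components. The stabiliser is $\mu_{N/m}^r$. Its standard generators are simultaneously conjugate to matrices $\left(\begin{smallmatrix}1&m\beta_j\\0&1\end{smallmatrix}\right)$, where $\beta_1,\dots,\beta_r$ are part of a basis of the integral symmetric matrices.
\item[(Y3)] The Hodge class $\lambda$ is the pullback of an ample class on the Satake compactification. Some positive multiple of $\lambda$, minus an effective boundary divisor, is ample.
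\end{itemize}

Fix $n\in\{3,5\}$ with $n\ne p$. For a multiple $N$ of $n$, let $K_N$ be the fixed field of $\rho^{-1}(\pm G(N))$ and let $B_N$ be the corresponding curve over~$k'$. Over $K_n$ a quadratic twist of $A$ has rational $n$-torsion, and so is semistable. Let $S\subset B_n$ be its set of points of bad reduction, and put
\[
\tau=\max\{0,\deg\Omega_{B_n}(S)\}.
\]

Let $\cI$ be the class of abelian varieties $A'$ over $K$ with a $K$-isogeny $A\to A'$ of $p$-power degree. We identify $TA'$ with $TA$. Let $E(A')$ be the Hodge bundle on $B_n$ of the same quadratic twist of $A'$, and put $h(A')=\deg E(A')$. The dual $A'^t$ is in $\cI$, and $h(A'^t)=h(A')$ by \cite[IX.2.4]{MB}.

Zarhin's trick~\cite{Zar} gives a principal polarisation on $(A'\times A'^t)^4$. Its Tate module is $(TA)^8$, with a $p$-power multiple of the product pairing. A symplectic basis gives a diagonal embedding $\iota\colon G\to\prod_\ell\Sp(16g,\ZZ_\ell)$ and compatible $k$-morphisms
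\begin{equation}\label{xN}
x_N\colon B_N\longrightarrow Y_N,\qquad \deg x_n^*\lambda=8h(A').
\end{equation}
They are equivariant for $\Gal(K_N/K)$, which acts on $Y_N$ through $\iota\rho$. The preimage of the boundary under $x_n$ is~$S$. If $h(A')=0$ then $x_n$ is constant by (Y3), contrary to~(a). So $h(A')$ is a positive integer.

\section{Modular groups}

We use two standard facts about a closed subgroup $H\subseteq G_\ell$. If $\ell\ge5$ and $H$ maps onto $\PSp(2g,\FF_\ell)$ then $H=G_\ell$. If $a\ge2$ and the image of $H$ mod~$\ell^{a+1}$ contains all elements congruent to $1$ mod~$\ell^a$, then $H$ contains the principal congruence subgroup of level~$\ell^a$. Also $G$ is topologically finitely generated, so it has only finitely many open subgroups of each index.

\begin{lemma}\label{open}
$\Pi(A)$ is open in $G$.
\end{lemma}
\begin{proof}
The curve and $A$ descend to a subfield $k_1\subseteq k'$ finitely generated over~$k$. Let $\Pi_1$ be the monodromy over the function field of the descended curve. Then $\Pi=\Pi(A)$ is normal in $\Pi_1$. Moreover $\Pi_1$ is open by (b), because a finitely generated field extension changes monodromy only by a finite index.

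There are only finitely many prime powers $m\ge3$ with $\Pi\subseteq\pm G(m)$. Indeed, for such $m$ the Galois group of $K_n$ acts on the $m$-torsion of the semistable twist by a quadratic character. This character is unramified since inertia is unipotent. Hence all these groups $A[m]$ are rational over one finite extension of~$K$. By (a) and the simplicity of $A_{\bar K}$, the trace of $A$ over that extension is zero. So its rational torsion is finite, by the Lang--N\'eron theorem~\cite{Con}.

For each $\ell$ we may therefore choose $\gamma\in\Pi$ with $\gamma_\ell\ne\pm1$. The group $\Pi\cap G_\ell$ contains the commutators of $\gamma$ with $\Pi_1\cap G_\ell$, so it is infinite. It is normalised by an open subgroup of $G_\ell$, and the Lie algebra of $G_\ell$ is simple, so it is open. For almost all $\ell$ we have $G_\ell\subseteq\Pi_1$ and may take $\gamma\not\equiv\pm1$ mod~$\ell$. Then $\Pi\cap G_\ell$ maps onto $\PSp(2g,\FF_\ell)$ and equals $G_\ell$.
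\end{proof}

For $M\ge2$, call $\gamma\in G$ {\em $M$-noncentral} if $\gamma\not\equiv\pm1$ mod~$m$ for every prime power $m>M$ prime to~$p$. For an open subgroup $H\subseteq G$, let $f(\gamma,H)$ be the Haar measure of $\{u\in G\mid u\gamma u^{-1}\in H\}$, where $G$ has measure~$1$. Estimates of the next kind occur in \cite{Bor} and, in much stronger form, in~\cite{FL}.

\begin{lemma}\label{fpr}
Given $M$ and $\eta>0$, the open subgroups $H\subseteq G$ such that $f(\gamma,H)>\eta$ for some $M$-noncentral $\gamma$ have bounded index.
\end{lemma}
\begin{proof}
Let $H$ range over these subgroups, and let $H_\ell$ be its projection to~$G_\ell$. By a theorem of Liebeck and Saxl~\cite{LS}, for $\ell\ge5$ a nontrivial element of $\PSp(2g,\FF_\ell)$ fixes a proportion at most $4/(3\ell)$ of the points in any nontrivial transitive action. So $H_\ell=G_\ell$ for $\ell>\ell_0=\max\{M,5,4/(3\eta)\}$.

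Next, for fixed $\ell$ the index of $H_\ell$ is bounded. Otherwise there is a sequence of pairs $(H_\ell,\gamma_\ell)$ along which the index tends to infinity. Passing to a subsequence, we may assume that $\gamma_\ell\to\gamma_\infty\ne\pm1$, and that the images of $H_\ell$ modulo each power of $\ell$ stabilise to those of a closed subgroup $H_\infty$. By the second standard fact, $H_\infty$ is not open. The set of $u\in G_\ell$ with $u\gamma_\infty u^{-1}\in H_\infty$ has measure at least~$\eta$. It is an $\ell$-adic analytic subset, so it has an interior point. Hence $H_\infty$ contains all conjugates of some noncentral element by some open subgroup. These generate an infinite closed subgroup with open normaliser. Such a subgroup is open, which is a contradiction.

Now let $\ell>\ell_0$ be prime to $|\Sp(2g,\FF_{\ell'})|$ for all $\ell'\le\ell_0$. Then $\PSp(2g,\FF_\ell)$ is not a composition factor of any $H_{\ell'}$ with $\ell'\ne\ell$, so it is not one of the image of $H$ in $\prod_{\ell'\ne\ell}G_{\ell'}$. It is therefore a composition factor of $H\cap G_\ell$, and $G_\ell\subseteq H$. This leaves a fixed finite set $T$ of primes. The intersection of $H$ with $\prod_{\ell\in T}(G_\ell\cap G(\ell))$ is the product of its Sylow subgroups, and each of those has bounded index in the corresponding~$H_\ell$. The lemma follows.
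\end{proof}

\section{Heights and isogenies}

Let $\Fr$ be the absolute Frobenius of $B_n$. For a semistable bundle $F$ of rank $r$, the slopes of $\Fr^*F$ differ by at most $(r-1)\max\{0,\deg\Omega_{B_n}\}$: see \cite{SB,Sun}. So every bundle $F$ of rank at most $g$ satisfies
\begin{equation}\label{frob}
\mu_{\max}(\Fr^*F)\le p\mu_{\max}(F)+g\tau,\qquad
\mu_{\min}(\Fr^*F)\ge p\mu_{\min}(F)-g\tau .
\end{equation}

The use of Harder--Narasimhan filtrations to produce infinitesimal subgroups comes from R\"ossler~\cite{Ros} and Yuan~\cite{Yua}. We combine it with descent along Frobenius, as in Szpiro's work on curves~\cite{Szp}.

\begin{proposition}\label{arakelov}
If $A'\in\cI$ has minimal height then $\mu_{\max}(E(A'))\le(g+1)p^g\tau$.
\end{proposition}
\begin{proof}
Write $E=E(A')$, so that $E^\vee$ is the Lie algebra of the semi-abelian model. Let $\gothg\subseteq E^\vee$ be a term of the Harder--Narasimhan filtration, and suppose that it is closed under the $p$-th power map $\Fr^*E^\vee\to E^\vee$. Then it is the Lie algebra of a finite flat subgroup $Q$ of height at most one. The filtration is Galois invariant, so the generic fibre of $Q$ descends to $K$ and $A'/Q\in\cI$. The exact sequence
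\[
0\to\gothg\to E^\vee\to E(A'/Q)^\vee\to\Fr^*\gothg\to0
\]
gives
\begin{equation}\label{quot}
h(A'/Q)=h(A')-(p-1)\deg\gothg .
\end{equation}

Suppose that $\mu_{\max}(E^\vee)>g\tau$. By \eqref{frob} the $p$-th power map vanishes on the maximal destabilising subbundle, and \eqref{quot} contradicts minimality. The dual of $A'$ is also minimal, so the same argument shows that
\begin{equation}\label{dual}
\mu_{\max}(E(A'^t)^\vee)\le g\tau .
\end{equation}

Let $E_1\subset\dots\subset E_q=E$ be the Harder--Narasimhan filtration, with slopes $\mu_1>\dots>\mu_q$, and put $\mu_{q+1}=0$. It is enough to show that
\[
\mu_j\le p\max\{\mu_{j+1},0\}+(g+1)\tau\qquad(1\le j\le q).
\]
Suppose this fails for some~$j$. Then $\deg E_j>0$. By \eqref{frob} there is no nonzero map $E_j\to\Fr^*(E/E_j)$, so $\gothg=(E/E_j)^\vee$ is closed under the $p$-th power map. Let $r$ be its rank, and let $\phi\colon A'\to A'/Q$ be the resulting isogeny of degree~$p^r$.

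The first de Rham cohomology extends to a bundle $\mathcal H$ on $B_n$, an extension of $E(A'^t)^\vee$ by $E$. Its Gauss--Manin connection has logarithmic poles on $S$ (\cite[III.9, VI]{FC}, applied to $(A'\times A'^t)^4$). By \eqref{dual} and our assumption, the linear map $E_j\to(\mathcal H/E_j)\otimes\Omega_{B_n}(S)$ is zero. So $E_j$ is horizontal.

At the generic point, consider the horizontal map $\phi^*\colon H^1_{\rm dR}(A'/Q)\to H^1_{\rm dR}(A')$. Its kernel has dimension $r$, by Dieudonn\'e theory. It maps $E(A'/Q)$ onto $E_j$, which has dimension $g-r$. Hence $E(A'/Q)=(\phi^*)^{-1}E_j$ is horizontal, that is, the Kodaira--Spencer map of $A'/Q$ vanishes.

The morphism \eqref{xN} for $A'/Q$ therefore factors through Frobenius. Homomorphisms of abelian varieties are unchanged by purely inseparable field extensions. So the projector onto the factor $A'/Q$ and the Galois descent datum both descend along Frobenius, and $A'/Q\cong A_1^{(p)}$ for some $A_1\in\cI$. By \eqref{quot},
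\[
h(A_1)=\frac1p\big(h(A')+(p-1)\deg(E/E_j)\big)=h(A')-\frac{p-1}{p}\deg E_j<h(A'),
\]
a contradiction.
\end{proof}

If $A$ is not ordinary, the isogeny $A\to A'$ may depend on continuous parameters. We remove them next.

Let $\mathcal N$ be the covariant Dieudonn\'e module of $A_{\bar K}$ with $p$ inverted. Each member of $\cI$ gives a lattice in~$\mathcal N$. Put $s=(2g)!$ and let $\Phi$ be the semilinear operator on $\mathcal N$ induced by the Verschiebung $A^{(p^s)}\to A$. Its slopes are integers, so we have a slope decomposition $\mathcal N=\bigoplus_{r=0}^s\mathcal N_r$. Call a lattice $\Lambda$ {\em split} if $\Lambda=\bigoplus\Lambda_r$ with $\Lambda_r\subset\mathcal N_r$ and $\Phi\Lambda_r=p^r\Lambda_r$. This is a form of complete slope divisibility~\cite{OZ}.

A $p$-divisible group over $\bar K$ is isogenous to a minimal one by an isogeny whose degree is bounded in terms of the height \cite{Man,LNV}, and minimal groups give split lattices. So there is an integer $c$, depending only on $g$ and $p$, such that every Dieudonn\'e lattice $L\subset\mathcal N$ satisfies $p^c\Lambda\subseteq L\subseteq\Lambda$ for some split~$\Lambda$.

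\begin{proposition}\label{split}
There is $A''\in\cI$ whose lattice is split and such that $h(A'')\le C_1\tau$.
\end{proposition}
\begin{proof}
Let $A'$ have minimal height, let $L$ be its lattice, and choose $\Lambda$ as above. Let $L_r$ be the projection of $L$ to $\mathcal N_r$. The lattices $\sum_{j=0}^a(p^{-r}\Phi)^jL_r$ increase with $a$ and lie between $p^c\Lambda_r$ and~$\Lambda_r$. So from $a=2gc$ on they are equal to one lattice $\hat L_r$, and $\Phi\hat L_r=p^r\hat L_r$.

Put $w=2gc+2c+2$ and $J_r=[(s-r)w,(s-r+1)w]$. Let $\theta$ be the convex function on $[0,(s+1)w]$ with $\theta(0)=0$ and slope $-r$ on~$J_r$. Then $\theta(a)+ra$ takes a constant value $m_r$ on $J_r$, and elsewhere it exceeds $m_r$ by at least the distance from $a$ to~$J_r$. We claim that
\begin{equation}\label{sum}
\sum_{a=0}^{(s+1)w}p^{\theta(a)}\Phi^aL=\bigoplus_rp^{m_r}\hat L_r .
\end{equation}
Call the right-hand side $P$. It contains the left-hand side. If $a\in J_r$ is at distance more than $c$ from both ends of $J_r$, then for $r'\ne r$ the $r'$-component of $p^{\theta(a)}\Phi^aL$ lies in $p^{m_{r'}+c+1}\Lambda_{r'}\subseteq pP$. There are $2gc+1$ consecutive such $a$, and the $r$-components of the corresponding terms generate $p^{m_r}\hat L_r$. So the left-hand side generates $P/pP$, and \eqref{sum} follows by Nakayama's lemma.

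The $a$-th term in \eqref{sum} is the lattice of $A'^{(p^{sa})}$, embedded by a quasi-isogeny defined over~$K$. After dividing all terms by one power of $p$, we may write $A'^{(p^{sa})}=A'/Q_a$ with $Q_a$ a finite subgroup scheme over~$K$. Put $A''=A'/\sum_aQ_a$. Its lattice is a multiple of $P$, so it is split. The homomorphism $\prod_aA'/Q_a\to A''$ is surjective on Dieudonn\'e modules, hence on Lie algebras. Therefore $E(A'')$ is a subsheaf of $\bigoplus_a(\Fr^{sa})^*E(A')$. Now apply \eqref{frob} and Proposition~\ref{arakelov}.
\end{proof}

From now on $h=h(A'')$, and $x_N$ denotes the morphism \eqref{xN} attached to~$A''$. Thus
\begin{equation}\label{upper}
0<h\le C_1\tau .
\end{equation}

\begin{corollary}\label{stable}
There is a multiple $m_0$ of $n$, depending only on $g$, $p$ and $i$, such that for every $N$ the closure of the image of $x_N$ in the $k$-variety $Y_N$ is stable under $\iota(G(m_0))$.
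\end{corollary}
\begin{proof}
Let $\QQ_{p^s}$ be the unramified extension of $\QQ_p$ of degree~$s$. The space
\[
\mathcal N^\circ=\bigoplus_r\{z\in\mathcal N_r\mid\Phi z=p^rz\}
\]
has dimension $2g$ over $\QQ_{p^s}$, and is the same whether it is computed over $\bar K_0$ or over~$\bar K$. A split lattice is spanned by its intersection with $\mathcal N^\circ$. The absolute Galois group of $K_0$ acts continuously on $\mathcal N^\circ$. Let $\Delta$ be the kernel of this action, and let $\Pi_\Delta\subseteq\Pi(A_0)$ be its image in~$G$.

The kernel of $A_{\bar K}\to A''_{\bar K}$ thus comes from a $\Delta$-invariant subgroup scheme of $A_0\otimes\bar K_0$. So the geometric generic point $\xi$ of $x_N$ lies in $Y_N(\bar K_0)$, and $\Delta$ acts on $\xi$ through $\iota(\Pi_\Delta)$. Galois conjugate points have the same image in the $k$-scheme $Y_N$. Hence the closure is stable under $\iota(\Pi_\Delta)$.

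The group $\Pi(A_0)/\Pi_\Delta$ is a quotient of a compact subgroup of $\GL(2g,\QQ_{p^s})$, so it has an open pro-$p$ subgroup of bounded index. The preimage of that subgroup contains $G(m_0)$, for some $m_0$ depending only on $g$, $p$ and~$i$. We may take $m_0$ divisible by all $\ell\le5$. Then $G(m_0)$ is a product of pro-$\ell$ groups and perfect groups, so it has no nontrivial pro-$p$ quotient. Therefore $G(m_0)\subseteq\Pi_\Delta$.
\end{proof}

\section{Torsion and boundary strata}

Write $\pi_N\colon Y_N\to Y_n$ for the projection. A {\em labelled subscheme} is a proper closed subscheme $Z\subset Y_n$, defined over $\overline{\FF}_p$, together with a locally constant function $\pi_N^{-1}(Z)\to\cG_N$ for each~$N$. We call this function the label. We require that translating a point by a deck transformation of $\pi_N$ conjugates its label by that transformation. We say that $Z$ is {\em $M$-noncentral} if the labels are nontrivial in $\cG_m$ for every prime power $m>M$ dividing~$N$. There are two families of examples.

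The first consists of logarithmic fixed loci, in the sense of Kato and Saito~\cite{KS}. For $\sigma\in\cG_m$ let $Z_\sigma\subseteq Y_m$ be the subscheme of the fixed locus whose ideal at a fixed point is generated by
\begin{equation}\label{logideal}
\sigma^*a-a\quad(a\text{ regular}),\qquad \sigma^*t_j/t_j-1,
\end{equation}
where the $t_j$ are equations of the boundary components through the point. This makes sense by (Y1), and does not depend on the choice of the~$t_j$.

\begin{lemma}\label{torsion}
Let $1\ne\sigma\in\cG_n$. As a set, $\pi_N^{-1}(Z_\sigma)$ is the disjoint union of the $Z_\gamma$, where $\gamma\in\cG_N$ runs over the lifts of~$\sigma$. With the label $\gamma$ on $Z_\gamma$, the subscheme $Z_\sigma$ is $2$-noncentral.
\end{lemma}
\begin{proof}
More generally, let $m\ge3$ divide $N$, let $\sigma\in\cG_m$ be arbitrary, and let $y\in Y_N$ lie over~$Z_\sigma$. The lifts of $\sigma$ that fix $y$ form a coset of the stabiliser $\mu_{N/m}^r$ in~(Y2). For such a lift $\gamma$, the value of $\gamma^*u_j/u_j$ at $y$ is an $(N/m)$-th root of unity, because $\sigma^*t_j/t_j$ has value~$1$. So there is exactly one lift with $y\in Z_\gamma$. Conversely $Z_\gamma$ maps into $Z_\sigma$. This proves the first statement.

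Apply the same uniqueness to $1\in\cG_m$. It shows that if $Z_\gamma\ne\emptyset$ and $\gamma$ is trivial in $\cG_m$ then $\gamma=1$. This proves the second statement.
\end{proof}

For the second family, let $D=\sum D_j$ be the boundary of $Y_n$. Given a nonempty set $J$ of indices and positive integers $a=(a_j)_{j\in J}$, put $D_{J,a}=\bigcap_{j\in J}D_j$. Through a point of $\pi_N^{-1}(D_{J,a})$ there passes exactly one boundary component above each $D_j$, $j\in J$. Let $\gamma_j$ be the standard generator of its inertia group, and give the point the label $\prod_j\gamma_j^{a_j}$.

\begin{lemma}\label{boundary}
If all $a_j\le R$ then $D_{J,a}$ is $nR$-noncentral.
\end{lemma}
\begin{proof}
By (Y2) the label is conjugate to $\left(\begin{smallmatrix}1&n\sum a_j\beta_j\\0&1\end{smallmatrix}\right)$. For $m\ge3$ this is trivial in $\cG_m$ only if $m$ divides every~$na_j$.
\end{proof}

\section{Modular forms}

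Put $H=\pm\Pi(A)$, which is open by Lemma~\ref{open}. Given $M$, choose a multiple $N$ of $m_0$ such that $G(N)\subseteq H$ and such that, for every $\ell\le M$, some power of $\ell$ greater than $M$ divides~$N$. If a label of an $M$-noncentral subscheme lies in the image of $\iota(H)$, then it is the image of an $M$-noncentral element of $H$, because the components at primes not dividing $N$ can be chosen freely.

For a labelled subscheme $Z$, let $P(Z)$ be the set of $v\in B_n$ such that $x_n(v)\in Z$ and, for every $w\in B_N$ above $v$, the label of $x_N(w)$ lies in the image of~$\iota(H)$. We write $\ord_vZ$ for the length at $v$ of $x_n^{-1}(Z)$.

\begin{proposition}\label{count}
Let $Z$ be an $M$-noncentral labelled subscheme and let $\epsilon>0$. There is a number $I$, depending only on $g,p,i,Z,M$ and $\epsilon$, with the following property. If $[G:H]>I$ and $x_n$ does not factor through $Z$, then
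\[
\sum_{v\in P(Z)}\ord_vZ\le\epsilon h .
\]
\end{proposition}
\begin{proof}
Let $\tilde Y\to Y_n$ be the blow-up of $Z$, with exceptional Cartier divisor~$F$. Choose a Cartier divisor $L$ on $\tilde Y$ such that $L$, $L+F$ and $L-F$ are very ample. The morphism $x_n$ lifts to~$\tilde Y$. By (Y3), some multiple of $\lambda$ is ample on $\tilde Y$ after subtracting an effective divisor supported on $F$ and the boundary. Hence
\[
\deg L|_{B_n}\le c_Zh
\]
for a constant $c_Z$ depending only on $Z$. Fix a positive integer $t\ge c_Z/\epsilon$. With $e=\dim Y_n$, fix $\eta>0$ such that $\eta et(1+t)^{e-1}<1$.

Let $W$ be the closure of the image of $B_N$ in $\tilde Y\times_{Y_n}Y_N$, taken over~$k$. It is an integral projective variety, finite over $\tilde Y$, of some dimension $d$ with $1\le d\le e$. We have no control over its degree, but this will not matter. By Corollary~\ref{stable} the group $U=G(m_0)$ acts on $W$ over~$\tilde Y$.

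The pullback of $F$ to $W$ is a sum of disjoint effective Cartier divisors $F_\alpha$, some perhaps empty, indexed by the connected components $\alpha$ of $\pi_N^{-1}(Z)$. Let $F'$ be the sum of those whose label lies in the image of $\iota(H)$. The number $F_\alpha\cdot L^{d-1}$ is constant on each $U$-orbit of components. Suppose that an orbit contains a component with label $\iota(\gamma)$, where $\gamma\in H$ is $M$-noncentral. The proportion of the orbit that contributes to $F'$ is the proportion of $u\in U$ with $u\gamma u^{-1}\in H$, so it is at most $[G:U]f(\gamma,H)$. By Lemma~\ref{fpr} this is at most $\eta$ once $[G:H]$ is large enough. Then
\begin{equation}\label{rare}
F'\cdot L^{d-1}\le\eta\,F\cdot L^{d-1}\le\eta\,L^d,
\end{equation}
all intersection numbers being taken on~$W$.

We now estimate the obstruction to the vanishing of a section of $mL$ to order $tm$ along~$F'$. Since $F-F'$ is disjoint from $F'$, we have $\cO(F')|_{F'}=\cO(F)|_{F'}$. Therefore
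\[
h^0(W,mL-tmF')\ge h^0(W,mL)-\sum_{j=0}^{tm-1}h^0(F',mL-jF).
\]
The divisor $(tm-j)L+j(L+F)$ is globally generated, so each term of the sum is at most $h^0(F',(1+t)mL)$. By \eqref{rare},
\[
h^0(W,mL-tmF')\ge\frac{L^d}{d!}\Big(1-\eta dt(1+t)^{d-1}\Big)m^d+O(m^{d-1}),
\]
which is positive for large~$m$.

The morphism $B_N\to W$ is dominant, so a nonzero section stays nonzero on~$B_N$. Thus $t\deg F'|_{B_N}\le\deg L|_{B_N}$. At every point of $B_N$ above $P(Z)$ the pullbacks of $F'$ and $F$ agree. Dividing by $[K_N:K_n]$, we obtain $t\sum_{v\in P(Z)}\ord_vZ\le c_Zh$.
\end{proof}

\section{Branch locus}

\begin{proposition}\label{branch}
For every $\epsilon>0$ there is a number $I$, depending only on $g,p,i$ and $\epsilon$, such that if $[G:H]>I$ then
\[
\deg\Omega_{B_n}(S)\le[K_n:K](2b-2)+\epsilon h .
\]
\end{proposition}
\begin{proof}
We regard $\Gal(K_N/K)$ as a subgroup of $\cG_N$; it is the image of~$\iota(H)$. Note that $[K_n:K]\le C_2=|\Sp(2g,\FF_n)|$.

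For $v\in B_n$ let $I_v\subseteq\Gal(K_n/K)$ be the inertia group and let $z$ be a uniformiser. For $1\ne\sigma\in I_v$ put
\[
j_v(\sigma)=\ord_v(\sigma z-z)\quad(v\notin S),\qquad
j_v(\sigma)=\ord_v(\sigma z/z-1)\quad(v\in S).
\]
The Hurwitz formula, with Hilbert's formula for the different, reads
\begin{equation}\label{hurwitz}
\deg\Omega_{B_n}(S)=[K_n:K](2b-2)+\sum_{v\in S}|I_v|+\sum_v\sum_{1\ne\sigma\in I_v}j_v(\sigma).
\end{equation}

By (Y3) we have $\sum_v\ord_vD\le C_3h$. Fix an integer $R\ge2C_2C_3/\epsilon$. Then the points with $\ord_vD>R$ contribute at most $\epsilon h/2$ to the first sum in \eqref{hurwitz}. Put $M=nR$ and choose $N$ as in the previous section.

Let $v\in S$ have $\ord_vD\le R$. Let $J$ index the boundary components through $x_n(v)$, and put $a_j=\ord_vD_j$. If $w\in B_N$ lies above $v$, then by (Y2) the completion of $K_N$ at $w$ is obtained from that of $K_n$ by adjoining $(N/n)$-th roots of functions of orders~$a_j$. So $\prod\gamma_j^{a_j}$ generates the inertia group of $w$ over $v$, and in particular lies in $\Gal(K_N/K)$. Thus $v\in P(D_{J,a})$, and $\ord_vD_{J,a}\ge1$.

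Now suppose that $j_v(\sigma)>0$. The functions \eqref{logideal} pull back to functions of order at least $j_v(\sigma)$, so
\[
j_v(\sigma)\le\ord_vZ_\sigma .
\]
Let $w$ lie above $v$. If $v\notin S$, lift $\sigma$ to an element $\gamma$ of the inertia group at~$w$. Then $\gamma$ fixes the interior point $x_N(w)$, so $x_N(w)\in Z_\gamma$. If $v\in S$, then $\sigma$ lies in the wild inertia group, and we lift it to an element $\gamma$ of the wild inertia group at~$w$. Then $\gamma u/u$ has value $1$ at $w$ for every $u\in K_N^\times$, and again $x_N(w)\in Z_\gamma$. In both cases $v\in P(Z_\sigma)$.

Finally, $x_n$ does not factor through $Z_\sigma$ for $1\ne\sigma\in\Gal(K_n/K)$. If it did, $\sigma$ would be induced on $n$-torsion by an automorphism of $(A''\times A''^t)^4_{\bar K}$. Since $\End(A_{\bar K})=\ZZ$, every such automorphism commutes with~$\iota(G)$. So $\sigma$ would come from the centre $\{\pm1\}$ of $\Sp(2g,\FF_n)$, and would be trivial.

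The two sums in \eqref{hurwitz} are therefore together at most
\[
\frac{\epsilon h}{2}+C_2\sum_{J,a}\ \sum_{v\in P(D_{J,a})}\ord_vD_{J,a}
+\sum_{1\ne\sigma\in\Gal(K_n/K)}\ \sum_{v\in P(Z_\sigma)}\ord_vZ_\sigma,
\]
where all $a_j\le R$. The labelled subschemes here belong to a finite list depending only on $g$, $p$ and~$R$. They are $M$-noncentral by Lemmas \ref{torsion} and~\ref{boundary}. Proposition~\ref{count}, applied to each with a sufficiently small constant in place of $\epsilon$, completes the proof.
\end{proof}

\section{Final calculation}

It remains to compare the two bounds.

\begin{theorem}\label{mainthm}
Given $g\ge2$, $p$, $b$ and $i$, there is a number $I$ with the following property. Let $k\subseteq k'$ be algebraically closed fields of characteristic $p$, and let $K$ be the function field of a curve of genus $b$ over~$k'$. Then every principally polarised abelian variety $A$ of dimension $g$ over $K$ satisfying {\rm(a)} and {\rm(b)} has $[G:\Pi(A)]\le I$.
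\end{theorem}
\begin{proof}
Take $\epsilon=1/(2C_1)$ in Proposition~\ref{branch}. We may assume that $[G:H]$ exceeds the bound given there. By \eqref{upper} we have $\tau=\deg\Omega_{B_n}(S)>0$ and $\epsilon h\le\tau/2$. Hence
\[
0<\tau\le2[K_n:K](2b-2).
\]
If $b\le1$ this is impossible, and we are done.

If $b\ge2$ it shows that $\tau$ and $h$ are bounded. So the genus of $B_n$ is bounded, and by (Y3) so is the degree of~$x_n$. Thus $x_n$ is a geometric fibre of a fixed family of maps from smooth projective curves to $Y_n$, over a base of finite type over~$\overline{\FF}_p$. After stratifying the base and making a finite surjective base change, we may assume that the reduced preimage of $D$ is a disjoint union of sections.

By (Y2) the pullbacks of all the covers $Y_N\to Y_n$ are tame along these sections. The specialisation theorem for tame fundamental groups \cite[XIII]{SGA} shows that the orders $[K_N:K_n]$ of their monodromy groups on the fibres are constant on each connected stratum. Hence there are only finitely many possibilities for
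\[
\sup_N\ \frac{|\Sp(2g,\ZZ/N)|}{[K_N:K_n]} .
\]
This number is finite by Lemma~\ref{open}, and it is at least $[G:\Pi(A)]$.
\end{proof}

Let $V\subseteq\cA_g$ be an irreducible closed subvariety over~$k$. We say that $V$ has {\em open monodromy} if its generic abelian variety, defined over a finite extension of $k(V)$, has monodromy open in~$G$. Let $V_\Gamma$ be any irreducible component of the preimage of $V$ in~$X_\Gamma$.

\begin{corollary}\label{subvar}
Suppose that $V$ has open monodromy, and let $b\ge0$. For all but finitely many congruence subgroups $\Gamma\subseteq\Sp(2g,\ZZ)$ of level prime to $p$, the following holds. If $K$ is a function field of genus at most $b$ over an algebraically closed field $k'\supseteq k$, and $\Spec K\to V_\Gamma$ is dominant, then the corresponding abelian variety over $\bar K$ is isogenous to one defined over~$k'$. If moreover $V$ meets the ordinary locus, then $V_\Gamma$ is not covered by curves of genus at most~$b$.
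\end{corollary}
\begin{proof}
The generic abelian variety of $V$ has automorphism group $\{\pm1\}$. The obstruction to realising the given point by a principally polarised abelian variety $A$ over $K$ therefore lies in $H^2(K,\ZZ/2)$. This group vanishes because $K$ has cohomological dimension at most~$1$.

Up to conjugacy, $\Pi(A)$ is contained in the closure of $\pm\Gamma$ in~$G$. Condition (b) holds, with $i$ depending only on~$V$. If (a) holds too, then Theorem~\ref{mainthm} bounds the index of $\Gamma$, which leaves finitely many groups.

Every finite subgroup scheme over $\bar K$ of an ordinary abelian variety defined over $k'$ is itself defined over~$k'$. So if $A$ is ordinary and (a) fails, then $A_{\bar K}$ and its polarisation are defined over $k'$, and $\Spec K\to V_\Gamma$ factors through $\Spec k'$.
\end{proof}

\begin{corollary}\label{siegel}
Let $g\ge2$ and $b\ge0$. For all but finitely many congruence subgroups $\Gamma\subseteq\Sp(2g,\ZZ)$ of level prime to $p$, neither $X_\Gamma$ nor the moduli space of curves of genus $g$ with level $\Gamma$ structure is covered by curves of genus at most $b$ over~$k$. In particular they are not uniruled, and not unirational.
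\end{corollary}
\begin{proof}
Both $\cA_g$ and the closure of the Torelli locus meet the ordinary locus. They have open monodromy, because their covers with symplectic level structure are irreducible \cite{FC,DM}. The Torelli map is quasi-finite, so Corollary~\ref{subvar} gives both statements.
\end{proof}

The first part of Corollary~\ref{subvar} also applies to the closure of every non-supersingular Newton stratum and central leaf, since these have open monodromy by~\cite{CO}.

\end{document}
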